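\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Eg}[Thm]{Example}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\ds}{/\!\!/}
\newcommand{\bG}{\bar G}
\newcommand{\bL}{\bar L}
\newcommand{\bM}{\bar M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bY}{\mathbf Y}
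\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\Ch}{\mathrm{Ch}}

\title{On the Deligne--Simpson Problem with Non-Connected Structure Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Given conjugacy classes in a complex reductive group, possibly non-connected, the Deligne--Simpson problem asks whether they contain an irreducible tuple with product $1$. We treat the case where one class is regular, with no condition on the eigenvalues or on the Jordan types of the other classes. We show that finitely many dimension inequalities, indexed by Levi subgroups, guarantee a solution in every reductive group. For simply connected groups the inequalities are also necessary, outside explicit degenerate tuples. For connected simply laced groups, at most one family of tuples is excluded. This carries the regular case of Crawley-Boevey's criterion beyond type $A$, in particular to $E_6$, $E_7$, $E_8$ and to $G\rtimes\Gamma$.
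\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\bG$ be a complex reductive group with identity component $G$, for instance $G\rtimes\Gamma$ with $\Gamma$ finite. By a \emph{class} we mean a $G$-conjugacy class in $\bG$. Fix a tuple of classes $\cC=(C_1,\dots,C_k)$, and assume that $\bG$ is generated by $G$ and the $C_j$. A \emph{solution} is a tuple $(x_j)\in\prod_jC_j$ with $x_1\cdots x_k=1$. It is \emph{irreducible} if the $x_j$ do not normalise a common proper parabolic subgroup of $G$.

Shu \cite{Shu19} introduced a genericity condition on $\cC$ under which every solution is irreducible, and found the dimension of the resulting character varieties for $\GL_n\rtimes\langle\sigma\rangle$. This leaves open whether there is any solution at all, and what happens to irreducibility when the eigenvalues are special. Together these questions form the Deligne--Simpson problem for $\bG$.

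For $\GL_n$, Simpson \cite{Sim} settled the case of a regular semi-simple class with generic eigenvalues; see \cite{Kos} for later work on generic eigenvalues. Crawley-Boevey \cite{CB04} conjectured the answer for arbitrary eigenvalues. His condition was shown to be sufficient in \cite{CBS}, and proofs of its necessity appeared only recently \cite{CBH,Shu25,Hen}. All these proofs go through quivers, which are not available for other groups; the case of reductive groups is raised as a further direction in \cite{Hen}. Beyond type $A$, the closest results known to us concern tuples of generic regular semi-simple classes \cite{GKNW} and an irregular variant of the problem \cite{KW}.

We now state our criterion. Write $A_G$ for the identity component of the centre of $\bG$, and put $G^1=[G,\bG]$. We assume the obvious necessary condition
\begin{equation}\label{det}
C_1\cdots C_k\subset G^1 .
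\end{equation}
Let $r$ be the smallest dimension of the centraliser of an element in the connected component containing $C_k$. The class $C_k$ is \emph{regular} if $\dim C_k=\dim G-r$. It need not be semi-simple.

A \emph{reduction} of $\cC$ is a tuple $\cD=(\bL,D_1,\dots,D_{k-1})$, where $\bL\ne\bG$ is the centraliser in $\bG$ of a cocharacter of $G$, and $D_j$ is a class of $\bL$ contained in the closure $\overline{C_j}$. We write $L=\bL\cap G$. There are finitely many reductions up to conjugation. Put
\begin{equation}\label{d}
d(\cD)=\sum_{j<k}\dim D_j-\dim L-r+2\dim A_L ,
\end{equation}
and define $d(\cC)$ by the same formula applied to $(\bG,C_1,\dots,C_{k-1})$. For regular $C_k$, this is the expected dimension of the character variety. We call $\cD$ \emph{resonant} if the coset $D_1\cdots D_{k-1}L^1$ meets the closure of $C_k^{-1}$. For $\GL_n$ this says that, for some distribution of the eigenvalues of $C_k$ among the blocks of $L$, the determinants multiply to $1$ in each block. Consider the condition
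\[
(\Sigma)\qquad d(\cD)\le d(\cC)\ \text{ for every reduction $\cD$, with strict inequality if $\cD$ is resonant.}
\]
For semi-simple $G$, we call $\cC$ \emph{degenerate} if it has a reduction with $\dim A_L=1$ and $d(\cD)=d(\cC)$, and there is a subgroup $S\supset A_L$ of type $A_1$ whose centraliser meets every $D_j$.

\begin{Thm}\label{A}
Suppose that $C_k$ is regular.
\begin{itemize}
\item[(i)] If $(\Sigma)$ holds, then there is an irreducible solution.
\item[(ii)] If there is an irreducible solution, then $d(\cD)\le d(\cC)$ for every reduction $\cD$.
\item[(iii)] If $G$ is semi-simple and simply connected and $\cC$ is not degenerate, then there is an irreducible solution if and only if $(\Sigma)$ holds. In this case the irreducible solutions modulo $G$ form an irreducible variety of dimension $d(\cC)$.
\end{itemize}
\end{Thm}

In the simply laced types, the hypothesis of (iii) can be removed almost entirely. We call \emph{model class} the unipotent class of Jordan type $(3,2^{n-2},1)$ in type $D_n$ with $n$ even, and the class $4A_1$ in types $E_7$ and $E_8$.

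\begin{Thm}\label{B}
Let $\bG=G$ be simply connected of type $A_n$ $(n\ge2)$, $D_n$ $(n\geq 4)$, $E_6$, $E_7$ or $E_8$, and let $C_k$ be regular. Exclude the case where exactly two of $C_1,\dots,C_{k-1}$ are non-central and both are central translates of the model class. Then there is an irreducible solution if and only if $(\Sigma)$ holds.
\end{Thm}

For example, if all the classes are unipotent, then every reduction is resonant, and $(\Sigma)$ says that $d(\cD)<d(\cC)$ for all $\cD$. At the other extreme, for generic eigenvalues only the weak inequalities matter, and by parts (i) and (ii) they decide the problem in every $\bG$. For $\GL_n$, the strict inequalities are the inequalities $p(\alpha)>\sum_ip(\beta_i)$ of \cite{CB04}. No root system needs to be attached to $\cC$: the weak inequalities take the place of the requirement that $\alpha$ be a root.

Both theorems rest on a statement about how the character variety varies with $C_k$. Put $X=C_1\times\dots\times C_{k-1}$, and call $\cC$ \emph{effective} if $X$ contains an irreducible tuple. Let $\Ch(\overline\cC)$ be the quotient by $G$ of the variety of tuples in $\prod_j\overline{C_j}$ with product $1$.

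\begin{Thm}\label{C}
Suppose that $\cC$ is effective. There is an integer $N\ge1$, defined in \S\ref{s:proofC} and depending only on $C_1,\dots,C_{k-1}$, with the following property. For every regular class $C_k$ satisfying \eqref{det}, the variety $\Ch(\overline\cC)$ is non-empty, has pure dimension $d(\cC)$, and has at most $N$ irreducible components. If $G$ is semi-simple and simply connected, $N$ is the number of components for general $C_k$.
\end{Thm}

\begin{Rem}
Tuples without a regular class are not treated here. For degenerate tuples not covered by Theorem \ref{B}, we obtain only (i) and (ii). Some restriction in (iii) is unavoidable: Example \ref{sp4} gives an irreducible solution in $\Sp_4$ for which $(\Sigma)$ fails.
\end{Rem}

In Section \ref{s:count} we add a flag at the last puncture and show that the number of stable flagged solutions over a finite field is essentially independent of the eigenvalues there. This gives Theorem \ref{C}. Section \ref{s:crit} deduces the criterion when $N=1$, and Section \ref{s:conn} proves that $N=1$ in the required cases. The last section treats $\GL_n\rtimes\langle\sigma\rangle$ and $\Sp_4$.

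Several ideas are borrowed. Deducing necessity from the connectedness of a resolved moduli space is Shu's strategy for $\GL_n$ \cite{Shu25,Shu26}, where the comparison with generic eigenvalues uses non-abelian Hodge theory. Comparing point counts of special and generic fibres goes back to \cite{CBV}. That only isolated characters contribute to generic counts is familiar from \cite{HLR,GKNW}. The group $W'$ of Section \ref{s:conn} is an affine analogue of Knop's little Weyl group \cite{Kn}, and detecting its missing reflections through $\SL_2$-stabilisers follows Losev \cite{Los}.

\numberwithin{Thm}{section}
\numberwithin{equation}{section}
\section{Preliminaries}

\subsection{Twisted conjugation}\label{s:tw}
We recall some facts from \cite{St,DM,Moh}. Fix a Borel subgroup $B=TU$ of $G$. Choose $\sigma$ normalising $T$ and $B$ such that the product map takes values in $G\sigma$:
\[
\mu:X\longrightarrow G\sigma,\qquad \mu(x)=x_1\cdots x_{k-1}.
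\]
Every element of $G\sigma$ is conjugate into $B\sigma$. Put $\cT=T\sigma/[T,\sigma]$ and $\fc=G\sigma\ds G$. Both have dimension $r$, which is also the rank of the centraliser of any semi-simple element of $G\sigma$. In particular, $r$ does not change on passing to a reduction.

The map $\cT\to\fc$ is finite and surjective, and its fibres are the orbits of $W^\sigma$, the $\sigma$-fixed part of the Weyl group. Each fibre of $G\sigma\to\fc$ consists of one dense regular class and finitely many classes of codimension at least $2$. So $\fc$ parametrises the regular classes. Write $\nu:X\to\fc$ for the map induced by $\mu$.

The image of $\mu$ lies in one coset of $G^1$. Let $\cT^1\subset\cT$ and $\fc^1\subset\fc$ be the subvarieties corresponding to this coset. Then $\cT^1$ is a single orbit of the torus $T^1=T\cap G^1$, of dimension $r-\dim A_G$. Put $\bar X=\prod_{j<k}\overline{C_j}$, and for $c\in\fc^1$ let $M_c$ be the fibre of $\bar X\ds G\to\fc^1$ over $c$. If $C_k^{-1}$ is the regular class over $c$, then $M_c=\Ch(\overline\cC)$.

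\subsection{Irreducible tuples}\label{s:irr}
For $x\in X$, the following are equivalent (\cite{Ri}, \cite[\S1]{Shu19}): $x$ is irreducible; its orbit is closed and its stabiliser is finite modulo $A_G$; the limit $\lim_{z\to0}\lambda(z)\cdot x$ exists only for cocharacters $\lambda$ of $A_G$.

Fix a non-degenerate $\bG$-invariant form on $\fg$. After right translation, the image of $d\mu_x$ is $\sum_j\Ad(x_1\cdots x_{j-1})(1-\Ad x_j)\fg$. Therefore
\begin{equation}\label{dmu}
(\operatorname{Im}d\mu_x)^\perp=\fg_x ,
\end{equation}
the Lie algebra of the stabiliser of $x$. It follows that, for any classes $C_1',\dots,C_k'$, the variety of irreducible solutions modulo $G$ is empty or has pure dimension
\begin{equation}\label{expdim}
\sum_{j\le k}\dim C'_j-2\dim G+2\dim A_G .
\end{equation}

\subsection{Reducible tuples}\label{s:red}
For a reduction $\cD$, put $X_\cD=\prod_jD_j$. The group $\bL$ is generated by $L$ and the $D_j$, so all our definitions apply to $\cD$. A reduction of $\cD$ is a reduction of $\cC$, and $\dim A_L>\dim A_G$.

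Let $x\in\bar X$ be reducible. Among the cocharacters $\lambda$ for which $x_L=\lim_{z\to0}\lambda(z)\cdot x$ exists, choose one whose centraliser $\bL$ is minimal. Then $x_L$ is irreducible in $\bL$: if it had a limit under a non-central cocharacter $\lambda'$ of $\bL$, we could replace $\lambda$ by $n\lambda+\lambda'$ with $n\gg0$. So the classes of the entries of $x_L$ form an \emph{effective} reduction $\cD$. If $P=LV$ is the parabolic subgroup defined by $\lambda$ and $x\in X$, then $x$ belongs to
\[
K_{\cD,P}=\prod_{j<k}(C_j\cap D_jV).
\]

\begin{Lem}\label{codim}
The reducible locus of $X$ is the union of the finitely many sets $G\cdot K_{\cD,P}$ with $\cD$ effective, and
\[
\codim_X\,G\cdot K_{\cD,P}\ \ge\ \tfrac12\big(d(\cC)-d(\cD)\big)+\dim A_L-\dim A_G .
\]
In particular, if $\cC$ is not effective, it has an effective reduction with $d(\cD)>d(\cC)$.
\end{Lem}
\begin{proof}
The first assertion was just proved. Lusztig's estimate \cite[\S4]{Lus} says that
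\[
\dim (C_j\cap yV)\le\tfrac12(\dim C_j-\dim D_j)\qquad(y\in D_j).
\]
Hence $\dim K_{\cD,P}\le\frac12(\dim X+\dim X_\cD)$. Since $K_{\cD,P}$ is $P$-stable, its $G$-saturation has codimension at least $\frac12(\dim X-\dim X_\cD)-\frac12(\dim G-\dim L)$. By \eqref{d}, this is the stated bound. If $\cC$ is not effective, one of these sets has codimension $0$.
\end{proof}

\section{Counting Flagged Solutions}\label{s:count}

\subsection{Stability}\label{s:stab}
Let $\cL$ be the set of centralisers in $\bG$ of the $\sigma$-invariant cocharacters of $T$. It is finite and closed under intersection. Fix an $N_{\bG}(T)$-invariant inner product on $X_*(T)_{\mathbb Q}$, and use it to identify characters with cocharacters. For $\bL\in\cL$ and $\theta\in X_*(T)_{\mathbb Q}$, let $\theta_L$ be the orthogonal projection of $\theta$ to $X_*(A_L)_{\mathbb Q}$. Choose $\theta$ regular and dominant, with $\theta_G=0$, such that
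\begin{equation}\label{gen}
\text{the centraliser of $\theta_L$ in $\bG$ is $\bL$, for every $\bL\in\cL$.}
\end{equation}
This excludes only finitely many proper subspaces.

Let $\mathbf X$ be the product of the connected components of $\bG$ containing $C_1,\dots,C_{k-1}$, and put $\bY=\{x\in\mathbf X\mid\mu(x)\in B\sigma\}$. The group $B$ acts on $\bY$, and there is an invariant map $\bY\to\cT$. A subscript $t$ will denote a fibre over $t\in\cT$.

A multiple of $\theta$ defines an ample line bundle on $\mathbf X\times G/B$. We call $x\in\bY$ (semi-)stable if $(x,B)$ is (semi-)stable for $G^1$, and write $\bY^{ss}$ for the semi-stable locus. By the Hilbert--Mumford criterion, irreducible tuples in $\bY$ are stable.

Every semi-stable point of $\bY$ is stable. Otherwise some semi-stable point $(x,B)$ with $x\in\bY$ would be fixed by a non-trivial torus of $G^1$, which we may assume to lie in $T$. This torus commutes with $\mu(x)\in B\sigma$, so it is fixed by $\sigma$, and its centraliser is some $\bL\ne\bG$ in $\cL$. Then $A_L$ fixes $(x,B)$. Semi-stability forces $\theta_L=0$, contrary to \eqref{gen}.

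For $\bL\in\cL$, put $\bY_L=\bY\cap\bL^{k-1}$, and define $\bY_L^{ss}$ using $L^1$, $B\cap L$ and $\theta-\theta_L$. Let $P_L=LV_L$ be the parabolic subgroup defined by $\theta_L$. Let $\bY_L^+$ be the set of $x\in\bY\cap(\bL V_L)^{k-1}$ whose projection to $\bY_L$ is semi-stable. The Kempf--Kirwan--Ness stratification (\cite{Kem,Kir}; see \cite[\S2.1]{HL} for varieties projective over an affine one) gives
\begin{equation}\label{KN}
\bY=\bigsqcup_{\bL\in\cL}B\times^{B\cap P_L}\bY_L^+,\qquad\text{and}\qquad \fg_x\cap\Lie B\subset\Lie P_L\ \text{ for }x\in\bY_L^+ .
\end{equation}
Indeed, the stratum of $(x,B)$ is determined by a rational cocharacter $\lambda$ under which $(x,B)$ has a limit that is semi-stable for the centraliser of $\lambda$, with the linearisation shifted by $\lambda$. This $\lambda$ is unique up to conjugation in its parabolic subgroup, which contains the stabiliser of $(x,B)$. After conjugating by $B$, we may take $\lambda$ in $T$. The limit of $\mu(x)$ lies in $B\sigma$ and commutes with $\lambda$, so the centraliser $\bL$ of $\lambda$ belongs to $\cL$. Since $A_L$ fixes the limit point, $\theta-\lambda$ is orthogonal to $X_*(A_L)$. Thus $\lambda=\theta_L$, which proves \eqref{KN}.

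\subsection{Passage to finite fields}
Choose a finitely generated ring $R\subset\mathbb C$ over which all these data are defined, $G$ is split, $\bG/G$ is constant, and \eqref{KN} holds in every fibre, for $\bG$ and for each member of $\cL$. Fix a homomorphism $R\to\Fq$. Until Proposition \ref{const} has been proved, groups and varieties stand for their sets of $\Fq$-points, and functions on $\bG$ are viewed as elements of the group algebra.

Let $\varphi$ be a $G$-invariant function on $\bG$, and let $y$ normalise two parabolic subgroups $LV$ and $LV'$ with a common Levi factor. Then
\begin{equation}\label{indep}
\sum_{v\in V}\varphi(yv)=\sum_{v\in V'}\varphi(yv).
\end{equation}
To see this, we may assume that $\varphi$ is supported on $Gy$. Let $e_V$ be the averaging idempotent of $V$. The left hand side, multiplied by $|G/V|$, is the trace of $a\mapsto\varphi ay^{-1}$ on $\mathbb C[G]e_V$. By \cite{HoLe}, right multiplication by $e_{V'}$ is an isomorphism from this space to $\mathbb C[G]e_{V'}$, and it commutes with our operator.

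Let $\varphi_j$ be the characteristic function of $C_j$. For $\bL\in\cL$ and $y\in\bL$, put $\varphi_{j,L}(y)=\sum_{v\in V_L}\varphi_j(yv)$. By \eqref{indep}, this operation is transitive. Define two functions on $\cT$ by
\[
n_L(t)=\sum_{y\in\bY_{L,t}}\ \prod_j\varphi_{j,L}(y_j),\qquad
n_L^{ss}(t)=\sum_{y\in\bY^{ss}_{L,t}}\ \prod_j\varphi_{j,L}(y_j).
\]
The proofs of the next two lemmas use only that each $\varphi_j$ is invariant and supported on one component. So it is enough to give them when the larger group involved is $\bG$.

\begin{Lem}\label{HN}
For every $\bM\in\cL$, we have $n_M=\sum_{\bL\subset\bM}n_L^{ss}$, the sum being over $\bL\in\cL$.
\end{Lem}
\begin{proof}
Take $\bM=\bG$. Fix $\bL\in\cL$ and $y\in\bY_L^{ss}$, and write $V=V_L$. Let $\psi_j$ be the restriction of $\varphi_j$ to $y_jV$, and put $\psi=\psi_1\cdots\psi_{k-1}\mu(y)^{-1}\in\mathbb C[V]$. The points of $\bY_L^+$ over $y$ have total weight
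\begin{equation}\label{four}
\sum_{v\in V\cap B}\psi(v)=\frac{|V\cap B|}{|V|}\sum_\rho\dim\rho\cdot\tr\rho(\psi\, e_{V\cap B}),
\end{equation}
where $\rho$ runs over the irreducible representations of $V$.

Suppose that $\rho$ contributes. Then it has a non-zero vector fixed by $V\cap B$. Moreover, its isomorphism class is fixed by each $y_j$, because $\psi_j$ commutes with $V$ and is supported on $y_jV$. Assume that $\rho$ is non-trivial. Grade $\fg=\bigoplus\fg_i$ by $\theta_L$, and filter $V$ accordingly. Let $i>0$ be maximal such that $V_{\ge i}$ acts non-trivially. It then acts through a non-trivial character of $\fg_i$, which is fixed by the $y_j$ and trivial on $\fg_i\cap\Lie B$. This character corresponds to a non-zero element of $\fg_{-i}\cap\Lie B$ fixed by all the $y_j$, contradicting \eqref{KN}.

So only the trivial representation contributes, and \eqref{four} equals $|V\cap B||V|^{-1}\prod_j\varphi_{j,L}(y_j)$. Since $[B:B\cap P_L]=|V|/|V\cap B|$, the stratum of $\bL$ contributes $n_L^{ss}$ to $n_G$.
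\end{proof}

Let $\chi$ be a character of $T/[T,\sigma]$. We regard it as a character of $B$, and as a function on $B\sigma$ and on $\cT$ with $\chi(\sigma)=1$. For a function $n$ on $\cT$, put $\hat n(\chi)=\sum_tn(t)\chi(t)$. Let $N_\chi$ be the stabiliser of $\chi$ in $N_{\bG}(T)$. It contains $\sigma$.

\begin{Lem}\label{hecke}
If $\bM\in\cL$ contains $N_\chi$, then $\hat n_L(\chi)=\hat n_{L\cap M}(\chi)$ for every $\bL\in\cL$.
\end{Lem}
\begin{proof}
Take $\bL=\bG$. Put $\varphi=\varphi_1\cdots\varphi_{k-1}$ and $\varphi_M=\varphi_{1,M}\cdots\varphi_{k-1,M}$. Then
\[
\hat n_G(\chi)=\sum_{y\in B\sigma}\varphi(y)\chi(y),\qquad \hat n_M(\chi)=\sum_{y\in B\sigma}\varphi_M(y)\chi(y).
\]
By \eqref{indep}, neither sum changes if we replace $B$ by the $\sigma$-stable Borel subgroup $(B\cap M)V_M$. Do so, and put $e=|B|^{-1}\sum_{b\in B}\chi(b)^{-1}b$.

For $w\in N_{\bG}(T)\setminus N_\chi$ we have $ewe=0$. By the Bruhat decomposition, $eye=0$ for every $y\notin\bM V_M$. Both $\varphi_j$ and $\varphi_{j,M}$ commute with $e$, so
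\[
\varphi_je=e\varphi_je=e\varphi_{j,M}e=\varphi_{j,M}e .
\]
Hence $\varphi e=\varphi_Me$. The restrictions of these two functions to $B\sigma$ are $\hat n_G(\chi)\sigma e$ and $\hat n_M(\chi)\sigma e$.
\end{proof}

Put $Y^{ss}=X\cap\bY^{ss}$ and $h=|N_{\bG}(T)/T|$.

\begin{Prop}\label{const}
For all $t\in\cT(\Fq)$ and $s\in T^1(\Fq)$, we have $|Y^{ss}_{s^ht}(\Fq)|=|Y^{ss}_t(\Fq)|$.
\end{Prop}
\begin{proof}
The right hand side is $n_G^{ss}(t)$. So we must show that $\hat n_G^{ss}(\chi)\ne0$ implies $\chi(s)^h=1$.

Suppose that $N_\chi$ fixes a cocharacter that is not central in $\bG$. Its centraliser $\bM\ne\bG$ belongs to $\cL$ and contains $N_\chi$. By Lemmas \ref{HN} and \ref{hecke}, for every $\bL\in\cL$ the sum of the $\hat n^{ss}_{L'}(\chi)$ over those $\bL'\subset\bL$ with $\bL'\not\subset\bM$ is zero. By induction on $\bL$, we get $\hat n_L^{ss}(\chi)=0$ whenever $\bL\not\subset\bM$. In particular $\hat n_G^{ss}(\chi)=0$.

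Otherwise, the norm map $s\mapsto\prod_{w\in N_\chi/T}w(s)$ sends the algebraic torus $T^1$ into the finite group $A_G\cap T^1$, and so is trivial on $T^1$. Applying $\chi$ gives $\chi(s)^{|N_\chi/T|}=1$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{s:proofC}
We return to $\mathbb C$ and assume that $\cC$ is effective, so that $Y^{ss}\ne\varnothing$. For $x\in Y^{ss}$, stability gives $\fg_x\cap\Lie B=\Lie A_G$. The conormal space of a fibre of $B\sigma\to\cT$ in $G\sigma$ is $\Lie(T^\sigma U)\subset\Lie B$. By \eqref{dmu}, the map $Y^{ss}\to\cT^1$ is therefore smooth, and each non-empty $Y_t^{ss}/B$ has pure dimension $d(\cC)$.

Any two points of $\cT^1$ can be written as $t$ and $s^ht$ with $s\in T^1$. Enlarge $R$ so that $s$, $t$ and the irreducible components of both fibres are defined over it. Proposition \ref{const} and the Lang--Weil estimate show that these fibres have the same number of components. \emph{We define $N\ge1$ to be this number.}

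Put $\bar Y^{ss}=\bar X\cap\bY^{ss}$. The variety $\bar Y_t^{ss}$ is open in the preimage, in the irreducible variety $\bar X$, of a smooth subvariety of the coset $\mu(X)G^1$. So all its components have dimension at least $\dim Y_t^{ss}$. The complement of $Y_t^{ss}$ in it is a finite union of varieties of the same kind for smaller classes, and these have smaller dimension. Hence $\bar Y_t^{ss}/B$ has $N$ components, all of dimension $d(\cC)$.

By geometric invariant theory, the map
\[
\bar Y^{ss}/B\longrightarrow(\bar X\ds G)\times_{\fc}\cT
\]
is proper. Its image contains every point lying over an irreducible tuple $x$, since for each $t$ over $\nu(x)$ we can conjugate $\mu(x)$ to an element of $B\sigma$ with image $t$. These points are dense. Indeed, some component of the target maps onto $\bar X\ds G$, and its $W^\sigma$-translates cover the target. So the map is surjective, and $\bar Y_t^{ss}/B\to M_c$ is surjective for every $t$ over $c$.

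Thus $M_c$ is non-empty, has at most $N$ components, and has dimension at most $d(\cC)$. Each component has dimension at least $\dim\bar X\ds G-\dim\fc^1=d(\cC)$.

Finally, let $G$ be semi-simple and simply connected, and let $y\in T\sigma$ be general, with images $t$ and $c$. Its centraliser $T^\sigma$ is connected. The reducible tuples map to finitely many proper subvarieties of $\fc$ by \S\ref{s:red}, so $\mu^{-1}(y)$ consists of irreducible tuples. Therefore
\begin{equation}\label{general}
Y_t^{ss}=B\times^{T^\sigma}\mu^{-1}(y),\qquad \nu^{-1}(c)=G\times^{T^\sigma}\mu^{-1}(y).
\end{equation}
By \eqref{expdim}, $\nu^{-1}(c)/G$ is dense in $M_c$, which therefore has $N$ components.\qed

\section{The Criterion}\label{s:crit}

\subsection{}
Let $\cD$ be an effective reduction. By Luna's theorem \cite{Lu75}, the map $\bar X^{A_L}\ds L\to\bar X\ds G$ is finite. So the same holds for $\overline{X_\cD}\ds L\to\bar X\ds G$. Let $M_c(\cD)$ be the intersection of the image of this map with $M_c$. It is closed and consists of reducible points.

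The set $M_c(\cD)$ is empty unless $c$ is the image of a point of $\fc^1_L$, the analogue of $\fc^1$ for $\cD$. If $C_k^{-1}$ is the regular class over $c$, this condition says exactly that $\cD$ is resonant. When it holds, Theorem \ref{C} applied to $\bL$ gives
\begin{equation}\label{McD}
M_c(\cD)\ne\varnothing,\qquad \dim M_c(\cD)=d(\cD).
\end{equation}

\begin{Prop}\label{eff}
The tuple $\cC$ is effective if and only if $d(\cD)\le d(\cC)$ for every reduction $\cD$. In this case, every reduction with $d(\cD)=d(\cC)$ is effective.
\end{Prop}
\begin{proof}
The inequalities imply effectivity by Lemma \ref{codim}. Conversely, let $\cC$ be effective. If $\cD$ is effective, choose $c$ in the image of $\fc_L^1$. Then $d(\cD)=\dim M_c(\cD)\le\dim M_c=d(\cC)$. If $\cD$ is not effective, Lemma \ref{codim} gives an effective reduction $\cD'$ of $\cD$ with $d(\cD)<d(\cD')\le d(\cC)$.
\end{proof}

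\subsection{Proof of Theorem \ref{A} (i) and (ii)}
Part (ii) follows from Proposition \ref{eff}.

Assume $(\Sigma)$. Then $\cC$ is effective, so $M_c=\Ch(\overline\cC)$ is non-empty of dimension $d(\cC)$. By \S\ref{s:red}, its reducible locus is the union of the $M_c(\cD)$ over the effective resonant reductions. By \eqref{McD} and $(\Sigma)$, this locus has dimension less than $d(\cC)$. By \eqref{expdim}, so does the set of irreducible points for which some $x_j$, with $1\le j\le k$, lies in $\overline{C_j}\setminus C_j$. Any remaining point of $M_c$ is an irreducible solution.\qed

\begin{Prop}\label{nec}
Suppose that $C_k$ is regular, that there is an irreducible solution, and that $N=1$. Then $(\Sigma)$ holds, and the irreducible solutions modulo $G$ form an irreducible variety of dimension $d(\cC)$.
\end{Prop}
\begin{proof}
By Theorem \ref{C}, $M_c$ is irreducible of dimension $d(\cC)$, and the irreducible solutions form a non-empty open subset of it. Suppose that $\cD$ is resonant with $d(\cD)=d(\cC)$. It is effective by Proposition \ref{eff}, so $M_c(\cD)=M_c$ by \eqref{McD}. Then every solution is reducible, a contradiction.
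\end{proof}

\section{Connectedness}\label{s:conn}

In this section, $G$ is semi-simple and simply connected, and $\cC$ is effective. By Proposition \ref{nec}, it remains to prove that $N=1$ under the hypotheses of Theorem \ref{A} (iii) and of Theorem \ref{B}.

\subsection{Monodromy}
Choose $\sigma$ preserving a pinning. The map $\zeta\mapsto\exp(2\pi i\zeta)\sigma$ identifies $\fc$ with $\ft^\sigma/\Wa$, where $\Wa$ is an affine Weyl group. It is generated by the reflections $s_H$ in its walls $H$. The centraliser of $\exp(2\pi i\zeta)\sigma$ is connected, and its Weyl group is the stabiliser of $\zeta$ in $\Wa$. The map $G\sigma\to\fc$ is smooth at regular elements. See \cite{St,Moh}.

Let $\tilde X\to X$ be the universal covering. It is finite, and $\tilde X$ is homogeneous under $G^{k-1}$. Let $\tilde X^\circ$ be the preimage in $\tilde X$ of the complement of the walls. Denote by $W'$ the image of $\pi_1(\tilde X^\circ)\to\Wa$. It is well defined up to conjugation.

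\begin{Lem}\label{mono}
The group $W'$ has finite index in $\Wa$. If $W'=\Wa$, then $N=1$.
\end{Lem}
\begin{proof}
Fix $t\in\cT$, and let $Y'$ be the base change of $Y^{ss}$ along $T\to\cT$, $s\mapsto s^ht$. By Proposition \ref{const}, $|Y'(\Fq)|=|T(\Fq)|\cdot|Y_t^{ss}(\Fq)|$. So the smooth equidimensional variety $Y'$ has exactly $N$ components. Each dominates $T$, and hence has irreducible general fibre.

The exponential map $\ft^\sigma\to\cT$ lifts to $T$. In view of \eqref{general}, the monodromy action on the $N$ components of a general fibre of $\nu$ therefore factors through $\Wa$. This action is transitive, since $X$ is irreducible. The stabiliser of a component is the image of the fundamental group of the part of $X$ lying over the complement of the walls. This image contains $W'$ with finite index.
\end{proof}

Consequently $\ft^\sigma/W'$ is the quotient of a torus by a finite group, and is finite over $\fc$. Since $\tilde X$ is normal, $\nu$ lifts to a morphism $\tilde\nu:\tilde X\to\ft^\sigma/W'$.

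\subsection{Divisors}
\begin{Lem}\label{div}
Let $E\subset X$ be a prime divisor that does not dominate $\fc$.
\begin{itemize}
\item[(i)] If a general $x\in E$ has finite stabiliser, then $\nu$ is smooth at $x$.
\item[(ii)] Otherwise, $E$ is the closure of $G\cdot K$ for an irreducible component $K$ of some $K_{\cD,P}$, where $\cD$ is effective, $\dim A_L=1$ and $d(\cD)=d(\cC)$. Moreover, $K\to X_\cD$ is surjective.
\end{itemize}
In both cases $\nu(E)$ has codimension $1$. Hence $W'$ is generated by reflections.
\end{Lem}
\begin{proof}
In case (i), $\mu$ is smooth at $x$ by \eqref{dmu}. So $\mu(E)$ has codimension $1$, and $\mu(x)$ is regular. This proves (i), and shows that $\nu(E)$ has codimension $1$.

In case (ii), a general point of $E$ is reducible, and the description of $E$ follows from Lemma \ref{codim} and Proposition \ref{eff}. The variety $K$ is stable under $L^{k-1}$, so it maps onto $X_\cD$. Thus $\nu(K)$ is dense in the image of $\fc_L^1$, which has dimension $r-1$.

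Since $\tilde X$ is simply connected, $\pi_1(\tilde X^\circ)$ is generated by meridians of divisors. Each of these divisors dominates the image of a wall, so each meridian maps to $1$ or to a reflection.
\end{proof}

\begin{Prop}\label{wall}
Let $H$ be a wall with $s_H\notin W'$. Then there are $\cD$ and $P$ as in Lemma \ref{div} (ii), and an irreducible component $\tilde K$ of the preimage of $K_{\cD,P}$ in $\tilde X$, such that:
\begin{itemize}
\item[(i)] $\tilde\nu(\tilde K)$ is dense in the image of $H$;
\item[(ii)] a general $y\in X_\cD$ is centralised by a subgroup $S\supset A_L$ of type $A_1$, namely the derived group of the centraliser of the semi-simple part of $\mu(y)$.
\end{itemize}
In particular, $\cC$ is degenerate.
\end{Prop}
\begin{proof}
The image of $H$ in $\ft^\sigma/W'$ is the zero set of a regular function: take an equation on a covering torus and multiply its translates. The variety $\tilde X$ is homogeneous under a semi-simple group, so it has no non-constant invertible function. Hence some prime divisor $\tilde E\subset\tilde X$ maps into the image of $H$. By Lemma \ref{div}, it does so dominantly. Let $E$ be the image of $\tilde E$ in $X$.

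As $s_H\notin W'$, the map $\ft^\sigma/W'\to\fc$ is ramified along the image of $H$. So $\nu$ is not smooth along $E$, and we are in case (ii) of Lemma \ref{div}. This gives (i).

Let $x\in K$ be general, with image $y\in X_\cD$. Then $y$ is irreducible in $\bL$. So $G\cdot y$ is closed, and $A_L$ is a maximal torus of the reductive group $G_y^\circ$. Suppose that $G_y^\circ=A_L$. In a representation of a one-dimensional torus, every non-zero vector of the null cone has finite stabiliser. Since $x$ has infinite stabiliser, Luna's slice theorem \cite{Lu73} shows that $x\in G\cdot y$. Then
\[
\dim E\le\dim X_\cD+\dim G-\dim L=\dim X-2,
\]
which is absurd. So $S=G_y^\circ$ has type $A_1$. It centralises the semi-simple part of $\mu(y)$, whose centraliser has semi-simple rank one by (i).
\end{proof}

Lemma \ref{mono} and Propositions \ref{wall} and \ref{nec} complete the proof of Theorem \ref{A}.

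\subsection{Simply laced groups}
In the same way, Theorem \ref{B} follows from the next proposition.

\begin{Prop}\label{ADE}
Let $G$ be as in Theorem \ref{B}, and suppose that $W'\ne\Wa$. Then $G$ has type $D_n$ with $n$ even, $E_7$ or $E_8$. Moreover, exactly two of $C_1,\dots,C_{k-1}$ are non-central, and both are central translates of the model class.
\end{Prop}

Choose $H$ with $s_H\notin W'$ and apply Proposition \ref{wall}. After conjugation, $S$ is the subgroup $\SL_2$ of the highest root $\alpha$, and $A_L$ is the image of $\alpha^\vee$. In type $A_n$ with $n\ge2$, the centraliser of $\alpha^\vee$ has a two-dimensional centre. So this type does not occur.

In the other types, $\alpha$ is a fundamental weight, and the centraliser of $S$ is the simply connected group $Z=[L,L]$. The $D_j$ form an effective tuple of classes of $Z$. Grade $\fg$ by $\alpha^\vee$. Then $\fg_1$ is an irreducible self-dual $Z$-module, and an element of $Z$ acting trivially on $\fg_1$ is central in $G$.

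Take $y_j\in D_j$, and put $\rho_j=\rk(y_j-1\mid\fg_1)$. We have $\dim C_j\ge\dim G\cdot y_j=\dim D_j+2\rho_j$. On the other hand, $d(\cD)=d(\cC)$ means that $\sum_j(\dim C_j-\dim D_j)=2\dim\fg_1+4$. Therefore
\begin{equation}\label{ranks}
\sum_{j<k}\rho_j\le\dim\fg_1+2,\quad\text{and equality implies $y_j\in C_j$ for all $j$.}
\end{equation}

\begin{Lem}\label{orth}
Let $m$ be even, $b\in\SO_m$ and $\tau\in\mathbb C$. Put $\epsilon=\rk(b^2-\tau b+1)$. If $\epsilon=0$, $1$ or $2$, then the centraliser of $b$ has dimension at least
\[
m^2/4,\qquad m^2/4-m/2,\qquad m^2/4-m+2,
\]
respectively. If $\epsilon=1$, then $\tau=\pm2$, and equality forces $\pm b$ to be unipotent of type $(3,2^{(m-4)/2},1)$.
\end{Lem}
\begin{proof}
Suppose that $\tau\ne\pm2$. The two roots of the polynomial have eigenspaces of the same dimension $(m-\epsilon)/2$, so $\epsilon$ is even. The centraliser has dimension $m^2/4$ if $\epsilon=0$, and $(m/2-1)^2+1$ if $\epsilon=2$.

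Otherwise, after changing signs, $\tau=2$. Let $l_i$ be the number of Jordan blocks of size at least $i$ for the eigenvalue $1$. This eigenvalue contributes $\frac12\sum_i(l_i^2+(-1)^il_i)$ to the dimension of the centraliser \cite[\S6.1]{CM}. Since $l_1+l_2=m-\epsilon$, the first two terms add up to
\[
\tfrac14\big((m-\epsilon)^2-1+(l_1-l_2-1)^2\big).
\]
For even $\epsilon$ this is at least $(m-\epsilon)^2/4$. If $\epsilon=2$, the two remaining dimensions contribute $1$ more. If $\epsilon=1$, the condition $\det b=1$ forces $b$ to be unipotent with $l_3=1$, and equality means that $l_1-l_2=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ADE} in type $D_n$]
Here $Z=\SL_2\times\Spin_m$ with $m=2n-4$, and $\fg_1=\mathbb C^2\otimes\mathbb C^m$. Let $y_j$ act as $a_j\otimes b_j$. If $a_j$ is non-central with trace $\tau_j$, then $\rho_j=m+\epsilon_j$, where $\epsilon_j=\rk(b_j^2-\tau_jb_j+1)$. If $a_j$ is central, then $\rho_j=0$ or $\rho_j\ge4$.

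The projections of $(D_j)$ to the two factors of $Z$ are effective, so both have $d\ge0$ by Theorem \ref{C}. For $\SL_2$, this shows that at least two of the $a_j$ are non-central. By \eqref{ranks}, there are exactly two, say for $j=1,2$. Moreover $\epsilon_1+\epsilon_2\le2$, and all the other $y_j$ are central in $G$.

For $\Spin_m$, the condition $d\ge0$ says that the dimensions of the centralisers of $b_1$ and $b_2$ add up to at most $m^2/2-m$. By Lemma \ref{orth}, $\epsilon_1=\epsilon_2=1$ and both bounds are attained. So $y_1$ and $y_2$ act unipotently on $\fg_1$, and their semi-simple parts are central in $G$. Their unipotent parts have type $(2,2)\cup(3,2^{n-4},1)$, which forces $n$ to be even. Finally, \eqref{ranks} is an equality, so $y_j\in C_j$ for all $j$.
\end{proof}

For type $E$ we argue by induction on the rank. Let $W'_Z\subset\Wa(Z)$ be the group attached to the effective tuple $(D_j)$ in $Z$.

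\begin{Lem}\label{descent}
If $W'_Z=\Wa(Z)$, then $W'$ contains the reflections in all walls orthogonal to $H$.
\end{Lem}
\begin{proof}
Let $\tilde X_\cD$ be the universal covering of $X_\cD$, and let $K'$ be a connected component of the smooth locus of $\tilde K\times_{X_\cD}\tilde X_\cD$. The map $K'\to\tilde X_\cD$ is $Z^{k-1}$-equivariant, so it is a fibre bundle. Its base is simply connected, so its fibres are connected.

Let $\Omega\subset\ker\alpha=\Lie(T\cap Z)$ be the set of points whose stabiliser in $\Wa$ is $\{1,s_\alpha\}$. Let $\mathcal K$ be the set of $(x,\zeta)\in K'\times\Omega$ such that $x$ and $\zeta$ have the same image in $Z\ds Z$. It is a $\Wa(Z)$-covering of a dense Zariski open subset of $K'$. Its monodromy group is $W'_Z$, so $\mathcal K$ is a connected manifold.

At each point of $\mathcal K$, we have $\tilde\nu(x)=W'\gamma\zeta$ for one of finitely many cosets $W'\gamma\subset\Wa$. By analytic continuation, a single $\gamma$ works everywhere. By Proposition \ref{wall} (i), we can choose it so that $\gamma(\ker\alpha)=H$.

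Let $s\in\Wa(Z)$ be a reflection. Comparing $(x,\zeta)$ with $(x,s\zeta)$ shows that $W'$ contains $\gamma s\gamma^{-1}$ or $\gamma s\gamma^{-1}s_H$. The second element fixes a subspace of codimension $2$. Since $G$ is simply laced, this subspace lies on only two walls. Stabilisers in the reflection group $W'$ are generated by reflections, so the second case would give $s_H\in W'$. Hence $\gamma s\gamma^{-1}\in W'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ADE} in type $E$]
We claim that $H$ can be chosen so that $W'_Z\ne\Wa(Z)$. Suppose not. Then the conclusion of Lemma \ref{descent} holds for every wall whose reflection is not in $W'$. Fix one such wall $H$. We may assume that its direction is $\alpha$, that is, $H$ is parallel to $\ker\alpha$.

Let $\Psi$ be the set of weights of $\fg_1$, and take $\beta\in\Psi$. The roots orthogonal to $\beta$ span a hyperplane, so one of them lies in $\Psi$. If the reflection in a wall of direction $\beta$ is not in $W'$, apply the lemma to that wall. In either case, $W'$ contains a reflection whose direction lies in $\Psi$. Now $\Wa(Z)\subset W'$ acts transitively on such reflections, because $\fg_1$ is minuscule. So $W'$ contains all of them. As $\alpha$ is a sum of two elements of $\Psi$, we get $s_H\in W'$, a contradiction. This proves the claim.

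For $E_6$, the group $Z$ has type $A_5$, which we have excluded. For $E_7$ and $E_8$, it has type $D_6$ and $E_7$ respectively. By induction, two of the $y_j$ are products of a central element of $Z$ with a model element $u\in Z$, and the others are central in $Z$.

The element $u$ is regular in a Levi subgroup of type $4A_1$, so it lies in the model class of $G$. The model classes of $D_6$, $E_7$ and $E_8$ have dimensions $36$, $70$ and $128$ \cite[\S\S6.1, 8.4]{CM}. Thus $u-1$ has rank $17$ on $\fg_1=\mathbb C^{32}$ for $E_7$, and rank $29$ on $\fg_1=\mathbb C^{56}$ for $E_8$. In both cases the rank is $\frac12\dim\fg_1+1$.

The centre of $Z$ acts on $\fg_1$ by $\pm1$. A sign $-1$ would give $\rho_j=\dim\fg_1$ and violate \eqref{ranks}. So all the central factors are central in $G$. Then \eqref{ranks} is an equality, and $y_j\in C_j$ for all $j$.
\end{proof}

\section{Double Coverings and a Degenerate Example}

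\subsection{Branched double coverings of the sphere}
Let $\sigma$ be the pinned outer involution of $\GL_n$. The branched case of \cite{Shu19} concerns an even number of classes in $\GL_n\sigma$. Each such class meets $\SL_n\sigma$. So the following proposition produces irreducible points of the corresponding $\GL_n\rtimes\langle\sigma\rangle$-character varieties of genus $0$, whatever the eigenvalues.

\begin{Prop}
Let $n\ge7$ and let $k\ge4$ be even. Any $k$ classes in $\SL_n\sigma$, the last of which is regular, admit an irreducible solution. These solutions modulo $\SL_n$ form an irreducible variety.
\end{Prop}
\begin{proof}
Let $\cD$ be a reduction. After conjugation, $\bL=L\langle\sigma\rangle$, where $L$ has diagonal blocks of sizes $l_1,\dots,l_m,n-2l,l_m,\dots,l_1$, with $l=\sum_il_i$ and $m=\dim A_L$. Let $\mathfrak v$ be the nilradical of the standard parabolic subalgebra with Levi factor $\Lie L$. Then
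\[
\dim\mathfrak v=2ln-3l^2+2\sum_{i<i'}l_il_{i'}\ \ge\ 2ln-3l^2+2(m-1).
\]
The semi-simple part of $y_j\in D_j$ is $L$-conjugate into $T\sigma$, and $\sigma$ fixes exactly $l$ roots of $\mathfrak v$. So $y_j-1$ has rank at least $\frac12(\dim\mathfrak v-l)$ on $\mathfrak v$ and on its dual. Hence $\dim C_j-\dim D_j\ge\dim\mathfrak v-l$, and
\[
d(\cC)-d(\cD)\ \ge\ 3(\dim\mathfrak v-l)-2\dim\mathfrak v-2m\ \ge\ l(2n-3l-3)-2 .
\]
The last expression is concave in $l$. For $n\ge7$ it is positive at $l=1$ and at $l=\lfloor n/2\rfloor$. So $(\Sigma)$ holds, $\cC$ is not degenerate, and Theorem \ref{A} applies.
\end{proof}

The bound on $n$ is sharp. Take $n=6$ and $k=4$, and let $C_1,C_2,C_3$ be the class of $\sigma$, whose centraliser is $\Sp_6$. The reduction with $l_1=3$ and $D_j=L\cdot\sigma$ has $d(\cD)=d(\cC)+2$. By Theorem \ref{A} (ii), there is no irreducible solution.

\subsection{The strict inequality can fail}
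\begin{Eg}\label{sp4}
Let $G=\Sp_4$ and $k=3$. For $j=1,2$, let $C_j$ be the semi-simple class with eigenvalues $(a_j,1,1,a_j^{-1})$, where $a_1$ and $a_2$ are general. Let $\cD$ be the reduction to $\GL_2$ in which $D_j$ has eigenvalues $(a_j,1)$. Then $d(\cD)=d(\cC)=0$.

Let $v_j$ and $w_j$ be eigenvectors of $x_j\in C_j$ for $a_j$ and $a_j^{-1}$, with $\langle v_j,w_j\rangle=1$. Put
\[
p=\langle v_1,v_2\rangle\langle w_1,w_2\rangle,\qquad p'=\langle v_1,w_2\rangle\langle w_1,v_2\rangle,\qquad \delta=1-p+p'.
\]
The map $(p,p'):X\to\mathbb C^2$ is surjective, and $\delta$ is the determinant of $(v_1,w_1,v_2,w_2)$.

If $pp'\delta\ne0$, then $(x_1,x_2)$ acts irreducibly on $\mathbb C^4$. Indeed, there is no common fixed vector, so a non-zero invariant subspace contains one of the four eigenvectors. It then contains them all.

The functions $\tr x_1x_2$ and $\det(1-x_1x_2)$ determine $\nu(x)$. The second is a constant multiple of $\delta^2$. With $\alpha_j=a_j-1$ and $\beta_j=a_j^{-1}-1$, the first is
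\[
\text{const}+(\alpha_1\beta_2+\beta_1\alpha_2)\,p-(\alpha_1\alpha_2+\beta_1\beta_2)\,p'.
\]
So the trace and $\delta$ are affine coordinates on the plane, and the reflection $\delta\mapsto-\delta$ preserves $\nu$.

The tuples of $X_\cD$ fill the line $p=0$. The mirror image of this line is distinct from the lines $p=0$, $p'=0$ and $\delta=0$. A general point of it therefore gives an irreducible solution whose third class is regular semi-simple and makes $\cD$ resonant. Thus $(\Sigma)$ fails for this solvable tuple.
\end{Eg}

\end{document}
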